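# Tarski monster Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every finite or countable field we construct an infinite-dimensional Lie algebra that is generated by any two linearly independent elements. This settles the existence problem for Lie algebra analogues of Tarski monsters. The associated graded algebra has cohomological dimension two and exponential growth, but no nonabelian free graded subalgebra.

## 1. Introduction

Call a Lie algebra a *Tarski monster* if it is infinite-dimensional and all its nonzero proper subalgebras are one-dimensional. Olshanskii constructed the corresponding groups [O]. Whether such Lie algebras exist is a long-standing question. Zusmanovich calls it "arguably, one of the most difficult problems in the abstract theory of infinite-dimensional Lie algebras" [Z1], and records it again as open in [Z2].

**Previous results.** Golod constructed finitely generated infinite-dimensional Engel Lie algebras [Go]. Bahturin and Olshanskii [BO] pointed out how scarce such examples are compared with group theory. They transferred the method of Olshanskii and Osin [OO] to obtain nil restricted Lie algebras, as limits of large algebras, over countable perfect fields. Nil examples of very slow growth are also known [Pe]. All these algebras are residually finite-dimensional, so they have infinite descending chains of subalgebras.

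Strong restrictions on subalgebras hold for Lie algebras of vector fields on curves [BI], but these too have infinite-dimensional proper subalgebras. A small cancellation theory for associative algebras with a basis of invertible elements is developed in [AKPR]. For chain conditions in Lie algebras see [AS, Ma]. To my knowledge, no infinite-dimensional Lie algebra with the minimal condition on subalgebras was known over any field.

**New results.** Throughout, $K$ is a finite or countable field of any characteristic.

**Theorem A.** *There are $2^{\aleph_0}$ pairwise non-isomorphic Tarski monster Lie algebras over $K$.*

These algebras are two-generated and satisfy both chain conditions on subalgebras. They are simple, since a one-dimensional ideal would lie in a two-dimensional subalgebra. They also answer the Lie version of Schmidt's problem, which asks for an infinite-dimensional algebra whose proper subalgebras are all finite-dimensional.

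**Theorem B.** *These monsters have generators $x,y$ for which the associated graded Lie algebra is $\mathfrak g=\langle x,y\mid w_1,w_2,\dots\rangle$, where the $w_n$ are homogeneous of degrees $d_1<d_2<\cdots$, and $U(\mathfrak g)$ has Hilbert series*
$$\Big(1-2t+\sum_n t^{d_n}\Big)^{-1}.$$
*The algebra $\mathfrak g$ has cohomological dimension two and exponential growth. No two homogeneous elements of $\mathfrak g$ generate a free Lie algebra of rank two.*

**Corollary C.** *There is a simply connected CW complex of finite type and Lusternik–Schnirelmann category at most two whose rational homotopy Lie algebra is infinite-dimensional and has no free graded subalgebra on two generators.*

Thus the Avramov–Félix conjecture on free subalgebras fails in the generality of spaces of finite type and finite category (see [FT, FHT] for background). Corollary C says nothing about finite complexes or local rings. The existence of Tarski monsters over uncountable fields is also left open.

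**Method.** As in [O, OO, BO], we add relations one at a time and pass to the limit. Each intermediate algebra has a filtration whose associated graded algebra is a semidirect product $Q\ltimes\mathbb L(V)$, with $\mathbb L(V)$ free. A relation whose leading term generates a free $U(Q)$-submodule of $V$ has no unexpected consequences (§3). This is a form of the inertness of Anick and Halperin–Lemaire [An, HL].

The difficulty is to find such a relation inside an arbitrary subalgebra, and to remain able to do so afterwards. We find it by refining the filtration with a Golod-type quotient (§§4–5). That quotient is built by imposing relations only at selected positions in words, an idea taken from work on nil algebras such as [LS]. The process can be repeated because freeness of a certain tensor square survives the new relation (§6).

## 2. The inductive framework

### Standard facts

Graded Lie algebras are positively graded by an integer called *weight*. Modules are weight-graded and bounded below. Tensor products over $K$ carry the diagonal action, and $X_Q=X/QX$. A module is *torsion-free* if every nonzero element has zero annihilator. Elements are *independent over* a ring if they form a basis of a free submodule.

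We write $\mathbb L(V)=\bigoplus_{j\ge1}\mathbb L_j(V)\subset T(V)$ for the free Lie algebra on $V$. We use the following standard facts (see [Ba, We]).

* **(F1)** By the PBW theorem, $U(G)$ is a domain, and is free on either side over the enveloping algebra of any subalgebra. In particular, submodules of free modules are torsion-free. A product of two nonzero elements of the augmentation ideal has PBW degree at least two, so it is not in $G$.
* **(F2)** Subalgebras of free Lie algebras are free (Shirshov–Witt). Two linearly independent elements of a free Lie algebra freely generate a subalgebra. If $V$ is a free $K[q]$-module, then $Kq\ltimes\mathbb L(V)$ is free (Lazard elimination).
* **(F3)** For a graded Lie algebra $Q$, a module $X$ is free if and only if $H_1(Q,X)=0$. The algebra $Q$ is free if and only if $H_2(Q,K)=0$.
* **(F4)** If $Q\subset Q'$ have enveloping algebras $A\subset A'$, then $(A'\otimes_AX)\otimes Y\cong A'\otimes_A(X\otimes Y)$. In particular, if $X$ is a free $A$-module, then $X\otimes Y$ is free for every $A$-module $Y$, and $Y\mapsto(X\otimes Y)_Q$ is exact. The map $y\mapsto1\otimes y$ identifies $Y$ with $(A\otimes Y)_Q$.

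### Degree functions

Order $\Gamma=\mathbb Z^s$ lexicographically, and let the first coordinate be the weight. A *degree function* on a Lie algebra $L$ is a map $\deg:L\setminus\{0\}\to\Gamma$ such that:

* the sets $L_{\le\gamma}=\{a:\deg a\le\gamma\}\cup\{0\}$ are subspaces, and $[L_{\le\gamma},L_{\le\delta}]\subset L_{\le\gamma+\delta}$;
* all weights are positive, and the space $L(n)$ of elements of weight at most $n$ (together with $0$) is finite-dimensional.

Only finitely many degrees of each weight occur, so the occurring degrees are well-ordered. Put $G=\operatorname{gr}L=\bigoplus_\gamma L_{\le\gamma}/L_{<\gamma}$. In $G$, "homogeneous" and "graded" refer to $\Gamma$.

For a subspace $H\subset L$, let $\operatorname{gr}H$ be the span of its leading terms. It has the same dimension as $H$. A quotient $L/I$ inherits a degree function by taking the least degree in each coset. Then $\operatorname{gr}(H/I)=\operatorname{gr}H/\operatorname{gr}I$ whenever $H\supset I$.

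Call the degree function *split* if we are given a graded decomposition
$$G=Q\ltimes N,\qquad N=\mathbb L(V),\qquad [Q,V]\subset V,$$
and a homomorphism $\Gamma\to\mathbb Z$, called *length*, that equals $0$ on the degrees of $Q$ and $1$ on those of $V$. Every homogeneous element then lies in $Q$ or in some $\mathbb L_j=\mathbb L_j(V)$. We always write $A=U(Q)$.

**Definition.** A split degree function is *admissible* if:

* **(A1)** $V$ is a submodule of an $A$-module $W$ such that $W\otimes W$ is free;
* **(A2)** every subalgebra $H\subset L$ with $\dim(\operatorname{gr}H\cap Q)\ge2$ satisfies $\operatorname{gr}H\cap V\ne0$.

The usual degree on a free Lie algebra of finite rank is admissible, with $Q=0$ and $W=V$.

**Lemma 2.1.** *For an admissible degree function:*

1. *$X\otimes V\otimes V$ embeds in a free module for every $A$-module $X$. So does $\mathbb L_j$ for $j\ge2$.*
2. *Every nonzero $q\in Q$ acts injectively on $N$.*
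3. *If $H\subset L$ is a subalgebra with $\dim H\ge2$, then $\dim(\operatorname{gr}H\cap N)\ge2$. In particular, $H$ is infinite-dimensional.*

*Proof.* Part 1 follows from (A1) and (F4). It gives part 2 on $\mathbb L_j$ for $j\ge2$. If $v\in V$ and $qv=0$, then $q(v\otimes v)=0$, so $v=0$.

The inequality in part 3 is clear if $\operatorname{gr}H\cap Q=0$. Otherwise choose a homogeneous $q\ne0$ in this intersection. There is also a homogeneous $c\neq0$ in $\operatorname{gr}H\cap N$, by counting dimensions if $\dim(\operatorname{gr}H\cap Q)=1$ and by (A2) otherwise. The elements $c$ and $[q,c]$ are nonzero and have different weights. The last assertion follows from (F2). ∎

Here is the inductive step. Its proof is completed in §7.

**Proposition 2.2.** *Let $L$ have an admissible degree function, let $H\subset L$ be a subalgebra with $\dim H\ge2$, and let $R\ge1$. There is $h\in H$ of weight greater than $R$ with the following property. For every $z\in L(R)$, the quotient $\bar L$ of $L$ by the ideal generated by $h-z$ has an admissible degree function such that $\bar L(n)$ is the image of $L(n)$ for all $n$, and $L(R)\to\bar L(R)$ is bijective.*

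### Refinement

Suppose the degree function is split, and let $N'\subset N$ be a graded ideal of $G$. Put
$$Q'=G/N',\quad C=U(N/N'),\quad A'=U(Q')=C\otimes A,\quad V'=N'/[N',N'].$$
Splitting off the last letter of a tensor defines a map
$$\partial:N\subset T(V)\otimes V\longrightarrow C\otimes V=A'\otimes_AV.$$
It is $A$-linear and satisfies $\partial[a,b]=\bar a\,\partial b-\bar b\,\partial a$, where bars denote images in $C$. It induces the Magnus embedding of $A'$-modules
$$V'\hookrightarrow A'\otimes_AV. \tag{1}$$
Indeed, $0\to T(V)\otimes V\to T(V)\to K\to0$ is a free resolution over $U(N')$, so $V'=H_1(N',K)$ is the kernel of $C\otimes V\to C$.

Put $N'_0=G$, $N'_1=N'$, and $N'_{j+1}=[N',N'_j]$ for $j\ge1$. The *refinement by $N'$* is the degree function
$$\deg'a=(\deg a,-j)\in\Gamma\times\mathbb Z,$$
where $j$ is maximal such that the leading term of $a$ lies in $N'_j$. Weights do not change. Since $N'$ is free,
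$$\operatorname{gr}'L=\bigoplus_{j\ge0} N'_j/N'_{j+1}=Q'\ltimes\mathbb L(V').$$
Thus the refinement is split, with length $j$. For every subalgebra $H\subset L$,
$$\begin{aligned}\operatorname{gr}'H\cap Q'&=\text{the image of }\operatorname{gr}H\text{ in }Q',\\ \operatorname{gr}'H\cap V'&=\text{the image of }\operatorname{gr}H\cap N'\text{ in }V'.\end{aligned}\tag{2}$$

**Lemma 2.3.** *Refinement preserves (A1), with $W'=A'\otimes_AW$.*

*Proof.* By (1) and (F1), $V'\subset W'$. As an $A$-module, $W'=C\otimes W$. By (F4), $W'\otimes W'\cong A'\otimes_A(W\otimes C\otimes W)$ is free. ∎

## 3. Imposing one relation

Let
$$P_L(t)=\prod_{n\ge1}(1-t^n)^{-\dim L(n)/L(n-1)}$$
be the Hilbert series of $U(\operatorname{gr}L)$ with respect to weight. The degree function extends to $U(L)$, and $\operatorname{gr}U(L)=U(G)$ by PBW. A dot denotes the adjoint action.

**Lemma 3.1.** *Let $L$ have a split degree function. Suppose $r\in L$ has weight $d$ and leading term $w\in V$, and that $w$ has zero annihilator in $A$. Let $I$ be the ideal generated by $r$. Then every nonzero $a\in I$ can be written as $a=u\cdot r$, with $u\in U(L)$ and $\deg a=\deg u+\deg r$. Moreover,*
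$$\operatorname{gr}(L/I)=Q\ltimes\mathbb L(V/Aw),\qquad I\cap L(d-1)=0,\qquad P_{L/I}^{-1}=P_L^{-1}+t^d.$$

*Proof.* Let $J$ be the ideal of $G$ generated by $w$. It is a free Lie algebra, and $G/J=Q\ltimes\mathbb L(V/Aw)$. Apply (1) to $J$. The class of $u\cdot w$ maps to $u\otimes w\in U(G/J)\otimes_AV$. Since $Aw\cong A$ and $U(G/J)$ is free over $A$, we get an isomorphism
$$U(G/J)\xrightarrow{\ \sim\ }J/[J,J],\qquad u\mapsto u\cdot w. \tag{3}$$

Let $U=U(G)$, and define $\phi:U\to J$ by $\phi(u)=u\cdot w$. Let $\Pi$ be the span of all products $\phi(u)u$. We claim that $\ker\phi=\Pi$.

Put $u*u'=\phi(u)u'$. Then $\phi(u*u')=[\phi u,\phi u']$, and
$$u*(u'*u'')=(u*u')*u''+u'*(u*u'').$$
Hence $\phi(\Pi)=0$, $\Pi*U=0$ and $U*\Pi\subset\Pi$. So $U/\Pi$ is a Lie algebra under $*$, and $\phi$ makes it a central extension of $J$. This extension splits because $J$ is free. The abelianization of $U/\Pi$ is $U/JU=U(G/J)$, so by (3) the central kernel is zero. This proves the claim.

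Now write $0\neq a\in I$ as $u\cdot r$ with $\deg u$ minimal. Suppose the leading term of $u$ lies in $\ker\phi$. By the claim, it is a linear combination of elements
$$\phi(b)b\quad\text{and}\quad\phi(b)b'+\phi(b')b$$
of degree $\deg u$, with $b,b'$ homogeneous. Choose lifts $\tilde b,\tilde b'\in U(L)$. The corresponding elements
$$(\tilde b\cdot r)\tilde b\quad\text{and}\quad(\tilde b\cdot r)\tilde b'+(\tilde b'\cdot r)\tilde b$$
annihilate $r$. Subtracting their combination from $u$ lowers $\deg u$, a contradiction.

Therefore $\deg a=\deg u+\deg r$, and the leading term of $a$ lies in $J$. It follows that $\operatorname{gr}I=J$ and $I\cap L(d-1)=0$. Finally, $U(G)\cong U(J)\otimes U(G/J)$ as graded spaces. Since $J$ is free, (3) gives $P_L=P_{L/I}/(1-t^dP_{L/I})$. ∎

## 4. A Golod-type quotient

**Proposition 4.1.** *Let $L$ have an admissible degree function, and let $k\ge2$. There is a graded ideal $N'\subset\bigoplus_{j>k}\mathbb L_j$ of $G$ such that:*

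1. *for every homogeneous $c\in N$ there is $D$ with $(\operatorname{ad}c)^DN\subset N'$;*
2. *with $C=U(N/N')$, the map $\psi:C\otimes\mathbb L_k\to C\otimes V$, $u\otimes h\mapsto u\,\partial h$, is injective.*

We obtain $N'$ as the annihilator of a module in which powers of each $c$ are killed at selected positions. First we choose the positions.

**Lemma 4.2.** *Let $(\ell_t,\rho_t)_{t\ge1}$ be pairs of integers with $\ell_t\ge1$. There are pairwise disjoint sets $\mathcal G_t$ of triples $(i,m,j)$ of positive integers, called gates, such that:*

* **(G1)** *if $(i,m,j)\in\mathcal G_t$, then $i\equiv m\equiv j\equiv\rho_t\pmod{\ell_t}$, $m-i>k$ and $j-m>k$;*
* **(G2)** *for any two distinct gates, the three entries of one of them are at distance greater than $k$ from the interval $[i,j]$ of the other;*
* **(G3)** *for each $t$, every sufficiently long interval in $[0,\infty)$ contains a gate of $\mathcal G_t$.*

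*Proof.* Write $\|\cdot\|$ for the distance to the nearest integer. We choose inductively $\theta_t\in(0,1/(12k))$, with $1,\theta_1,\dots,\theta_t$ linearly independent over $\mathbb Q$, and place the intervals of $\mathcal G_t$ inside
$$Z_t=\{\xi\in\mathbb R:\|\theta_t\xi\|<1/4\}.$$

At stage $t$ consider the set
$$Y_t=\{n\in\mathbb Z:\ n\equiv\rho_t\ (\mathrm{mod}\ \ell_t),\ \ \|\theta_sn\|>1/3\text{ for all }s<t\}.$$
By Kronecker's theorem, rotation of the torus by $\ell_t(\theta_1,\dots,\theta_{t-1})$ is minimal. Hence $Y_t$ meets every sufficiently long interval. Its points are at distance greater than $k$ from each $Z_s$ with $s<t$.

Choose $\theta_t$ so small that every component of $Z_t$ contains a triple of points of $Y_t$ satisfying (G1). Select one such triple in each component contained in $(0,\infty)$. The components recur periodically and are more than $k$ apart. This gives (G2) and (G3). ∎

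*Proof of Proposition 4.1.*

**Step 1: the module.** Since $K$ is countable, we can enumerate all pairs $(c_t,\rho_t)$, where $c_t\ne0$ is a homogeneous element of $N$, of length $\ell_t$, and $\rho_t$ is a residue modulo $\ell_t$. Apply Lemma 4.2. To a gate $g=(i,m,j)\in\mathcal G_t$ attach the $A$-submodule
$$U_g=A\cdot c_t^{(j-i)/\ell_t}\subset V^{\otimes(j-i)},$$
where the power is taken in $T(V)$. For integers $0\le a\le b$, put
$$E[a,b]=V^{\otimes(b-a)}\Big/\sum_{g:\ [i,j]\subset[a,b]}V^{\otimes(i-a)}\otimes U_g\otimes V^{\otimes(b-j)}.$$

Set $M_n=E[0,n]$ and $M=\bigoplus_nM_n$. Then $M$ is the quotient of $T(V)$ by a graded, $Q$-invariant right ideal. Therefore
$$N'=\{h\in N:Mh=0\}$$
is a graded ideal of $G$. Since $M_n=V^{\otimes n}$ for $n\le k$, it lies in $\bigoplus_{j>k}\mathbb L_j$.

Let $c\in N$ be nonzero and homogeneous of length $\ell$. By (G3), there is $e$ such that every interval $[n,n+e\ell]$ with $n\ge0$ contains a gate attached to $c$ with $i\equiv n\pmod\ell$. Thus $Mc^e=0$. Expanding $(\operatorname{ad}c)^{2e}h$ in $T(V)$ proves assertion 1.

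**Step 2: injectivity on $M$.** For a right $C$-module $X$, define
$$\psi_X:X\otimes\mathbb L_k\to X\otimes V,\qquad \xi\otimes h\mapsto\xi\,\partial h.$$
We show that $\psi_M$ is injective. On $M_n\otimes\mathbb L_k$ it is the restriction of the natural surjection
$$\pi:M_n\otimes V^{\otimes k}\longrightarrow M_{n+k-1}\otimes V.$$
If no gate ends in $(n,n+k-1]$, then $\pi$ is bijective.

Otherwise let $g=(i,m,j)$ end at $j=n+s$, with $1\le s\le k-1$. By (G1), $m<n$. By (G2), every other gate in $[0,n+k-1]$ lies in one of
$$[0,i-k),\qquad(i+k,m-k),\qquad(m+k,j-k).$$
Consequently
$$M_n=M_i\otimes E_1\otimes E_2,\qquad E_1=E[i,m],\quad E_2=E[m,n].$$
Also $E_1=E[i,m-2]\otimes V\otimes V$, so $E_1$ is torsion-free by Lemma 2.1.

By (G1), the generator of $U_g$ factors at position $m$. Hence
$$\ker\pi=M_i\otimes A(e_1\otimes e_2)\otimes V^{\otimes(k-s)}$$
for some homogeneous $e_1\in E_1$ and $e_2\in E_2\otimes V^{\otimes s}$. We may assume that both are nonzero. It suffices to show that
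$$\big(A(e_1\otimes e_2)\otimes V^{\otimes(k-s)}\big)\cap\big(E_1\otimes E_2\otimes\mathbb L_k\big)=0.$$

Suppose a nonzero element of this intersection is written as $\sum_\lambda u_\lambda(e_1\otimes e_2)\otimes t_\lambda$, with the $u_\lambda\in A$ homogeneous and linearly independent, and all $t_\lambda\ne0$. Its component of largest weight in the factor $E_1$ is
$$\sum_{u_\lambda\text{ of maximal weight}}u_\lambda e_1\otimes e_2\otimes t_\lambda.$$
This component also lies in $E_1\otimes E_2\otimes\mathbb L_k$. The $u_\lambda e_1$ are linearly independent, so $e_2\otimes t_\lambda\in E_2\otimes\mathbb L_k$ for these $\lambda$.

Applying a suitable linear functional on $E_2$ gives $b\,t_\lambda\in\mathbb L_k$ with $0\ne b\in V^{\otimes s}$. Both factors have positive length, which contradicts (F1). So $\psi_M$ is injective.

**Step 3: injectivity on $C$.** Give $M\otimes C$ the diagonal right action of $N/N'$. For $f\in C$ and homogeneous $u\in C$,
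$$(\xi\otimes u)f=\xi f\otimes u+(\text{terms of larger weight in the factor }C).$$
Taking components of least weight in $C$, we deduce from Step 2 that $\psi_{M\otimes C}$ is injective.

The module map $C\to M\otimes C$, $u\mapsto(1\otimes1)u$, is injective, because its component in $M_0\otimes C$ is $1\otimes u$. Hence $\psi_C=\psi$ is injective. ∎

## 5. Independent leading terms in a given subalgebra

**Proposition 5.1.** *Let $L$ have an admissible degree function, let $H\subset L$ be a subalgebra with $\dim H\ge2$, and let $R\ge1$. There is an admissible refinement for which $\operatorname{gr}'H\cap V'$ contains four elements that are independent over $A'$ and homogeneous of the same degree, of weight greater than $R$.*

*Proof.* By Lemma 2.1, choose linearly independent homogeneous $a,b\in\operatorname{gr}H\cap N$. They freely generate a Lie algebra. Its component of bidegree $(3,3)$ has dimension three. Let $h_1,h_2,h_3$ be a basis of this component, and let $k$ be their length. Refine by the ideal $N'$ of Proposition 4.1.

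**Step 1: an element with zero annihilator.** For large $D$, the element $c=(\operatorname{ad}h_1)^Dh_2$ lies in $\operatorname{gr}H\cap N'$. For some $f\in C$,
$$\partial c=\psi\big(\bar h_1^{D}\otimes h_2+f\otimes h_1\big).$$
The argument of $\psi$ is nonzero, because $h_1\notin N'$ and $C$ is a domain. The module $C\otimes\mathbb L_k=A'\otimes_A\mathbb L_k$ embeds in a free $A'$-module by Lemma 2.1. Since $\psi$ is injective and $A'$-linear, the class $v\in\operatorname{gr}'H\cap V'$ of $c$ has zero annihilator in $A'$.

**Step 2: four independent elements.** Let $B\subset C$ be the enveloping algebra of the Lie algebra generated by $\bar a,\bar b$. Write
$$\partial h_i=p_i\,\partial a+q_i\,\partial b$$
with homogeneous $p_i,q_i\in B$. Since $\psi$ is injective, the three rows $(p_i,q_i)\in B^2$ are left linearly independent over $B$.

If any two nonzero homogeneous elements of the domain $B$ had a nonzero common left multiple, Gaussian elimination would give a dependence among these rows. So there are nonzero homogeneous $u_1,u_2\in B$ with $Bu_1\cap Bu_2=0$. Both have positive weight. By (F1), also $A'u_1\cap A'u_2=0$.

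By induction on length, distinct words of the same length in $u_1,u_2$ are left independent over $A'$. Take four distinct long words having the same number of occurrences of $u_1$ and the same number of occurrences of $u_2$. Applying them to $v$ gives the required elements. They lie in $\operatorname{gr}'H$, since $\bar a,\bar b\in\operatorname{gr}'H$ by (2).

**Step 3: admissibility.** Lemma 2.3 gives (A1). For (A2), let $H_1\subset L$ be any subalgebra such that the image of $X=\operatorname{gr}H_1$ in $G/N'$ has dimension at least two. By (2), we must show that $X\cap N'\not\subset[N',N']$.

There is a homogeneous $a_1\in(X\cap N)\setminus N'$. This follows by counting dimensions if $\dim(X\cap Q)\le1$, and otherwise from (A2) and $V\cap N'=0$. Choose a homogeneous $b_1\in X$ linearly independent of $a_1$ modulo $N'$.

The algebra $Kb_1+N$ is free. This is clear if $b_1\in N$. If $b_1\in Q$, then $b_1$ acts injectively on the graded space $V$. So $V$ is free over $K[b_1]$, and (F2) applies.

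Let $E$ be the subalgebra generated by $a_1,b_1$. Then $P=E+N'\subset Kb_1+N$ is free. Suppose that $X\cap N'\subset[N',N']$. Since $[P,P]=[E,E]+[P,N']$, we have
$$N'\cap[P,P]\subset(E\cap N')+[P,N']=[P,N'].$$
Hopf's formula gives $H_2(P/N',K)=0$, so $P/N'$ is free by (F3). The images of $a_1,b_1$ therefore generate it freely. But $(\operatorname{ad}a_1)^D[a_1,b_1]\in N'$ for large $D$, a contradiction. ∎

## 6. Preserving freeness of the tensor square

Let $p\ge0$ be the characteristic of $K$.

**Lemma 6.1.** *Let $S=S_0[f_1,\dots,f_4]$ be a polynomial ring over a commutative $K$-algebra $S_0$. Let $S^\flat$ be a subspace whose elements involve only monomials $f^\beta$ with $\beta\in p\mathbb Z^4$.*

1. *If $f_is\in S^\flat$ for all $i$, then $s=0$.*
2. *If $f_is_j-s'_if_j\in S^\flat$ for all $i,j$, then there is $s\in S$ with $s_j=s'_j=sf_j$ for all $j$.*

*Proof.* The standard basis vectors $\epsilon_1,\dots,\epsilon_4$ are distinct modulo $p\mathbb Z^4$. This gives part 1.

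For part 2, fix $\beta\in\mathbb Z^4$. Let $\mu_j$ and $\mu'_j$ be the coefficients of $f^{\beta+\epsilon_j}$ in $s_j$ and $s'_j$, taken to be zero if an exponent is negative. Then $\mu_j=\mu'_i$ unless $\beta+\epsilon_i+\epsilon_j\in p\mathbb Z^4$.

The exceptional pairs $(i,j)$ form a matching in the complete bipartite graph on $4+4$ vertices. Removing a matching leaves this graph connected. So all eight coefficients have a common value $\mu(\beta)$. If it is nonzero, then $\beta+\epsilon_j\ge0$ for all $j$, and hence $\beta\ge0$. Take $s=\sum_\beta\mu(\beta)f^\beta$. ∎

**Proposition 6.2.** *Suppose $V\subset W$ are $A$-modules as in (A1), and $v_1,\dots,v_4\in V$ are homogeneous of the same degree and independent over $A$. Let $Q'=Q\ltimes V$, with $V$ abelian, and put*
$$S=\operatorname{Sym}V,\qquad A'=U(Q')=S\otimes A,\qquad W'=A'\otimes_AW=S\otimes W.$$
*Let $(f_1,f_2,f_3,f_4)=(-v_2,v_1,-v_4,v_3)$ in $S$, and let $\omega=\sum_if_i\otimes v_i\in W'$. Then $\omega$ has zero annihilator in $A'$. If $\overline W=W'/A'\omega$, then $\overline W\otimes\overline W$ is a free $A'$-module.*

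*Proof.* Put $V_0=\bigoplus_iAv_i$. The element $\omega$ is nonzero and lies in the free submodule $A'\otimes_AV_0$ of $W'$. This proves the first assertion.

**Step 1: a three-term complex.** Tensor the resolution $0\to A'\to W'\to\overline W\to0$ with itself over $K$. By (F4) and Lemma 2.3, the result is a free resolution of $\overline W\otimes\overline W$.

Write $X^\circ$ for a module $X$ made into a right module by $\xi q=-q\xi$. Then $(X\otimes Y)_{Q'}=X^\circ\otimes_{A'}Y$. Taking coinvariants in our resolution, and adjusting signs, shows that $H_1(Q',\overline W\otimes\overline W)$ is the middle homology of
$$A'\xrightarrow{\ \delta_2\ }(A'\otimes_AW)\oplus(W^\circ\otimes_AA')\xrightarrow{\ \delta_1\ }W^\circ\otimes_AA'\otimes_AW, \tag{4}$$
where
$$\delta_2(u)=\Big(\sum_juf_j\otimes v_j,\ \sum_iv_i\otimes f_iu\Big),\qquad
\delta_1(\xi,\eta)=\sum_iv_i\otimes f_i\xi-\sum_j\eta f_j\otimes v_j.$$
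By (F3), it suffices to prove that (4) is exact in the middle.

**Step 2: a reduction.** The three terms of (4) are
$$S\otimes A,\qquad(S\otimes W)\oplus(W\otimes S),\qquad(W\otimes S\otimes W)_Q.$$
Each is an exact functor of the $A$-module $S$. For the last term, this uses the freeness of $W\otimes W$. The maps depend on $S$ only through the action of $A$ and multiplication by elements of $V_0$.

Filter $S$ by the powers of the ideal $V_0S$. This filtration is finite in each weight, and both maps raise it by one. The associated graded complex is (4) with $S$ replaced by $\operatorname{Sym}(V_0\oplus V/V_0)$, and with the inclusion $V_0\subset W$ unchanged. Its exactness implies that of (4). We may therefore assume that
$$S=\operatorname{Sym}(V_0\oplus V_1)$$
for an $A$-module $V_1$, and that $A'=S\otimes A$ is the corresponding enveloping algebra.

**Step 3: differentiation.** Let $d:S\to\Omega=S\otimes V_0$ be the derivation with $dv=1\otimes v$ for $v\in V_0$ and $dV_1=0$. It is $A$-linear, and $\Omega$ is a free $A$-module. Put $S^\flat=\ker d$.

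Extend $f_1,\dots,f_4$ to a basis of $V_0$, and adjoin a basis of $V_1$. With respect to these polynomial variables, elements of $S^\flat$ are killed by every $\partial/\partial f_i$. So Lemma 6.1 applies to $S^\flat$. We also have the following fact.

> $(*)$ Let $Y\subset Y'$ be $A$-modules and let $z_1,\dots,z_4\in S\otimes Y$. If $\sum_iv_i\otimes z_i$ vanishes in $(W\otimes S\otimes Y')_Q$, then every $z_i$ lies in $S^\flat\otimes Y$.

To see this, apply $d$ to the middle factor. Since $\Omega$ is free, the map
$$(V_0\otimes\Omega\otimes Y)_Q\longrightarrow(W\otimes\Omega\otimes Y')_Q$$
is injective by (F4). Its source is $\bigoplus_iv_i\otimes\Omega\otimes Y$. Hence $(d\otimes1)z_i=0$ for every $i$, proving $(*)$.

**Step 4: exactness.** Suppose $\delta_1(\xi,\eta)=0$. Project the last factor $W$ to $W/V_0$, and let $\bar\xi\in S\otimes(W/V_0)$ be the image of $\xi$. The terms involving $\eta$ vanish. By $(*)$, all $f_i\bar\xi$ lie in $S^\flat\otimes(W/V_0)$. Lemma 6.1(1) gives $\bar\xi=0$. The symmetric argument applies to $\eta$. Thus
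$$\xi=\sum_j\xi_j\otimes v_j,\qquad\eta=\sum_iv_i\otimes\eta_i,\qquad\xi_j,\eta_i\in A'.$$
Applying $(*)$ with $Y=V_0$ and $Y'=W$ now gives
$$f_i\xi_j-\eta_if_j\in S^\flat\otimes A\qquad\text{for all }i,j. \tag{5}$$

Fix a homogeneous basis $(u_\lambda)$ of $A$. Define the *order* of $\sum s_\lambda u_\lambda\in A'$, with $s_\lambda\in S$, to be the largest weight of a $u_\lambda$ that occurs. Then $u_\lambda f_j-f_ju_\lambda$ has smaller order than $u_\lambda$.

Let $e$ be the largest order among the $\xi_j$ and $\eta_i$. For $u_\lambda$ of weight $e$, let $s_j$ and $s'_i$ be its coefficients in $\xi_j$ and $\eta_i$. By (5), $f_is_j-s'_if_j\in S^\flat$. Lemma 6.1(2) gives $s^{(\lambda)}\in S$ with $s_j=s'_j=s^{(\lambda)}f_j$ for all $j$.

Subtracting $\delta_2\big(\sum_\lambda s^{(\lambda)}u_\lambda\big)$ from $(\xi,\eta)$ leaves either zero or a cycle of smaller order. By induction, $(\xi,\eta)$ is a boundary. ∎

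## 7. Proofs of the main results

### Proof of Proposition 2.2

Refinement does not change weights. By Proposition 5.1 we may therefore assume that $\operatorname{gr}H\cap V$ contains elements $v_1,\dots,v_4$ that are independent over $A$ and homogeneous of the same degree, of weight greater than $R$. Choose $h\in H$ with leading term
$$w=[v_1,v_2]+[v_3,v_4].$$

Refine once more, by $N'=[N,N]$. Then $Q'=Q\ltimes V$ with $V$ abelian. The class of $w$ in $V'$, again written $w$, maps under (1) to the element $\omega$ of Proposition 6.2. So it has zero annihilator in $A'$.

For $z\in L(R)$, the refined leading term of $h-z$ is $w$. Let $I$ be the ideal generated by $h-z$, and give $\bar L=L/I$ the quotient of the refined degree function. Then $\bar L(n)$ is the image of $L(n)$. By Lemma 3.1, $L(R)\to\bar L(R)$ is bijective, and
$$\operatorname{gr}\bar L=Q'\ltimes\mathbb L(\overline V),\qquad\overline V=V'/A'w.$$
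Since $\overline V\subset W'/A'\omega$, Proposition 6.2 gives (A1).

For (A2), let $H_1/I$ be a subalgebra of $\bar L$ whose associated graded algebra meets $Q'$ in dimension at least two. Let $X=\operatorname{gr}H_1$, taken before the last refinement. By (2),
$$\dim(X\cap Q)+\dim(X\cap V)\ge2.$$
Condition (A2) for $L$ shows that $X\cap V\ne0$. If $X\cap Q\neq0$, act on $X\cap V$ by a nonzero homogeneous element of $X\cap Q$ and use Lemma 2.1(2). In every case, $X\cap V$ contains linearly independent homogeneous elements $v,v'$.

By (2), it remains to show that $[v,v']$ has nonzero image in $\overline V$. In the grading by length in $V$, the component of $V'$ of length two is $\Lambda^2V$, and that of $A'w$ is $Aw$. For $0\ne u\in A$,
$$uw=u(v_1\wedge v_2)+u(v_3\wedge v_4).$$
Both summands are nonzero, because $Av_1\otimes Av_2$ and $Av_3\otimes Av_4$ are torsion-free. They are bivectors on the independent subspaces $Av_1\oplus Av_2$ and $Av_3\oplus Av_4$. So $uw$ has rank at least four, whereas $v\wedge v'$ has rank two. Thus $v\wedge v'\notin Aw$, which proves (A2). ∎

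### Proof of Theorem A

Start with the free Lie algebra $F$ on $x,y$ and its usual degree. Enumerate all pairs $(a_n,b_n)\in F\times F$. We construct successive quotients of $F$ with admissible degree functions.

At stage $n$, do nothing if the images of $a_n,b_n$ in the current quotient are linearly dependent. Otherwise apply Proposition 2.2 twice to the subalgebra they generate, once with $z=x$ and once with $z=y$, in either order.

In each application, with current algebra $L$, choose $R\ge5$ so that:

* $R$ exceeds the weights of $a_n,b_n$ and of all earlier relators;
* $\dim L(R)\ge n$.

The first condition keeps $a_n,b_n$ linearly independent for the second application, and makes the values of $R$ increase. The second can be met because $x,y$ remain linearly independent, so $L$ is infinite-dimensional by Lemma 2.1(3). For the same reason, infinitely many stages impose relations.

Let $L_\infty$ be the quotient of $F$ by all these relations. Each chosen space $L(R)$ injects into every later quotient, and hence into $L_\infty$. So $L_\infty$ is infinite-dimensional.

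If $a_n,b_n$ are linearly independent in $L_\infty$, they were so at stage $n$. The subalgebra they generate then contains $x$ and $y$. Thus $L_\infty$ is a Tarski monster.

At infinitely many stages we may choose which of $x,y$ to use first. Fix a rule for all other choices. Where two runs first differ, they impose $h=x$ and $h=y$ for the same element $h$. Since $x\ne y$ in every limit, the two runs give different ideals of $F$. We obtain $2^{\aleph_0}$ ideals. There are only countably many homomorphisms from $F$ to a given countable algebra, so we obtain $2^{\aleph_0}$ isomorphism classes. ∎

### Proof of Theorem B and Corollary C

We use the following criterion of Anick [An]; see also [HL]. Let $w_1,w_2,\dots\in K\langle x,y\rangle$ be homogeneous of degrees $2\le d_1<d_2<\cdots$. Suppose the quotient by these elements has Hilbert series $(1-2t+\sum t^{d_n})^{-1}$. Then it has global dimension at most two, and it is the homology of the differential graded algebra $K\langle x,y,e_1,e_2,\dots\rangle$ with $de_n=w_n$.

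In our construction, the weight filtration is always induced by degree in $x,y$. By the first assertion of Lemma 3.1, each new relation factors $\bigoplus_nL(n)/L(n-1)$ by the ideal generated by one homogeneous element. The degrees of these elements satisfy $6\le d_1<d_2<\cdots$. By the last assertion of that lemma, the $n$th relation adds $t^{d_n}$ to $P_L^{-1}$.

Each graded component eventually stabilizes. This gives the presentation and Hilbert series in Theorem B. By Anick's criterion, $\mathfrak g$ has cohomological dimension at most two. It is not free, so its cohomological dimension is exactly two.

The function $1-2t+\sum t^{d_n}$ is negative at $t=2/3$. Hence the Hilbert series of $U(\mathfrak g)$ has radius of convergence less than one. By the PBW product formula, $\mathfrak g$ has exponential growth.

Suppose two homogeneous elements of $\mathfrak g$ freely generated a free Lie algebra of rank two. By comparison of leading terms, their lifts to $L_\infty$ would do so too. But these lifts generate the simple algebra $L_\infty$, a contradiction. This proves Theorem B.

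For Corollary C, take $K=\mathbb Q$ and scale the $w_n$ to have integer coefficients. Interpret $w_n$ as a sum of iterated Whitehead products in $\pi_{2d_n+1}(S^3\vee S^3)$, and form
$$X=(S^3\vee S^3)\cup_{\{w_n\}}\bigcup_ne^{2d_n+2}.$$
This complex is simply connected and of finite type. It is the mapping cone of a map between wedges of spheres, so its category is at most two.

Its Lie model is the free differential graded Lie algebra on $x,y,e_1,e_2,\dots$, with $x,y$ in degree two and $de_n=w_n$ [FHT, §24]. Over $\mathbb Q$, taking enveloping algebras commutes with homology. Anick's criterion therefore gives $\pi_*(\Omega X)\otimes\mathbb Q\cong\mathfrak g$, with degrees doubled. The corollary follows from Theorem B. ∎

## References

* **[AS]** R. K. Amayo, I. Stewart, *Infinite-dimensional Lie Algebras*, Noordhoff, 1974.
* **[An]** D. Anick, Non-commutative graded algebras and their Hilbert series, *J. Algebra* 78 (1982).
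* **[AKPR]** A. Atkarskaya, A. Kanel-Belov, E. Plotkin, E. Rips, Group-like small cancellation theory for rings, arXiv:2010.02836.
* **[Ba]** Yu. Bahturin, *Identical Relations in Lie Algebras*, VNU Science Press, 1987.
* **[BO]** Yu. Bahturin, A. Olshanskii, Large restricted Lie algebras, arXiv:math/0608764.
* **[BI]** L. Buzaglo, C. Ingalls, Lie subalgebras of vector fields on curves, arXiv:2606.21748.
* **[FHT]** Y. Félix, S. Halperin, J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.
* **[FT]** Y. Félix, J.-C. Thomas, Sur la structure des espaces de L.S. catégorie deux, *Illinois J. Math.* 30 (1986).
* **[Go]** E. S. Golod, On nil-algebras and finitely approximable $p$-groups, *Izv. Akad. Nauk SSSR Ser. Mat.* 28 (1964).
* **[HL]** S. Halperin, J.-M. Lemaire, Suites inertes dans les algèbres de Lie graduées, *Math. Scand.* 61 (1987).
* **[LS]** T. H. Lenagan, A. Smoktunowicz, An infinite dimensional affine nil algebra with finite Gelfand–Kirillov dimension, *J. Amer. Math. Soc.* 20 (2007).
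* **[Ma]** O. Mathieu, Weakly Noetherian Lie algebra and the Sierra–Walton conjecture, arXiv:2605.18116.
* **[O]** A. Yu. Olshanskii, An infinite group with subgroups of prime orders, *Izv. Akad. Nauk SSSR Ser. Mat.* 44 (1980).
* **[OO]** A. Yu. Olshanskii, D. V. Osin, Large groups and their periodic quotients, *Proc. Amer. Math. Soc.* 136 (2008).
* **[Pe]** V. Petrogradsky, Clover nil restricted Lie algebras of quasi-linear growth, arXiv:2004.01713.
* **[We]** C. Weibel, *An Introduction to Homological Algebra*, Cambridge University Press, 1994.
* **[Z1]** P. Zusmanovich, On the utility of Robinson–Amitsur ultrafilters, arXiv:0911.5414.
* **[Z2]** P. Zusmanovich, On Lie $p$-algebras of cohomological dimension one, arXiv:1601.00352.
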